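# Colouring LS₊-perfect graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A graph is LS₊-perfect if one round of the semidefinite operator of Lovász and Schrijver, applied to the edge inequalities, produces its stable set polytope. This class contains all perfect, t-perfect, h-perfect and near-bipartite graphs. We prove that the chromatic number of an LS₊-perfect graph is bounded by a function of its clique number. This follows from a structural theorem that also contains the χ-boundedness of graphs with no odd hole. The same theorem shows that graphs with no odd wheel as a t-minor have bounded chromatic number, a case left open by Chudnovsky, Cook, Davies, Oum and Tan. We also prove their conjecture that complements of h-perfect graphs are linearly χ-bounded, with the optimal bound $\lfloor 3\omega/2\rfloor$.

## 1 Introduction

For a graph $G=(V,E)$, let $\chi(G)$, $\omega(G)$ and $\alpha(G)$ be its chromatic, clique and stability numbers. The *stable set polytope* $\operatorname{SSP}(G)$ is the convex hull of the incidence vectors $\mathbf 1_S$ of the stable sets $S$ of $G$. The graph is *t-perfect* [6] if this polytope is described by non-negativity, edge and odd cycle inequalities. It is *h-perfect* if clique inequalities are allowed as well.

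Chudnovsky, Cook, Davies, Oum and Tan [4] proved that t-perfect graphs have bounded chromatic number and that h-perfect graphs satisfy $\chi\le\omega+O(1)$. Thus the tightness of a relaxation for a single stable set forces a good partition into stable sets. We show that this persists for the semidefinite relaxation of Lovász and Schrijver [12].

Let $K(G)$ be the cone of vectors $(x_0,x)\in\mathbb R\times\mathbb R^V$ with $0\le x_v\le x_0$ for all $v\in V$ and $x_u+x_v\le x_0$ for all $uv\in E$. A vector $x$ belongs to $\operatorname{LS}_+(G)$ if there is a symmetric positive semidefinite matrix $Y$, indexed by $\{0\}\cup V$, such that

$$Ye_0=\operatorname{diag}Y=(1,x),\qquad Ye_v\in K(G),\qquad Y(e_0-e_v)\in K(G)\quad\text{for all }v\in V.$$

We always have $\operatorname{SSP}(G)\subseteq\operatorname{LS}_+(G)$, and $G$ is *LS₊-perfect* if equality holds. The maximum weight stable set problem can be solved in polynomial time on such graphs [12].

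If positive semidefiniteness is dropped, equality holds precisely for the t-perfect graphs [12]. With it, the class includes all h-perfect graphs. It also includes all *near-bipartite* graphs, that is, graphs in which the non-neighbours of each vertex induce a bipartite graph (see [2, 12]). Examples are odd wheels, odd antiholes and complete joins of 5-cycles. The last have $\chi=3\omega/2$, so no bound of the form $\omega+O(1)$ is possible.

**Theorem 1.1.** *Every LS₊-perfect graph $G$ satisfies $\chi(G)\le 2^{2000^{\omega(G)-1}}$.*

We deduce this from a statement that does not involve polytopes. A *t-contraction* at a vertex $w$ with a stable neighbourhood identifies $w$ and all its neighbours to one vertex. A *t-minor* is obtained by vertex deletions and t-contractions [9].

Let $C$ be an induced odd cycle, and let $h\notin V(C)$ have at least two neighbours on $C$. These neighbours cut $C$ into paths called *sectors*, an odd number of which have odd length. The graph induced by $C$ and $h$ is an *odd wheel* if $h$ is adjacent to all of $C$. We call it a *partial wheel* with *hub* $h$ if there are at least two odd sectors and $h$ has a non-neighbour on $C$.

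Let $\Pi$ be the graph obtained from $K_4$ by subdividing once each of the three edges at one vertex. A graph is *tame* if neither $\Pi$ nor any partial wheel is a t-minor of it.

**Theorem 1.2.** *Every tame graph $G$ satisfies $\chi(G)\le 2^{2000^{\omega(G)-1}}$.*

The main technical theorem of [4] bounds the chromatic number of graphs with no odd wheel t-minor and odd girth at least 11. Its authors remark that they can weaken the girth assumption to triangle-freeness, but leave open the case with triangles. Theorem 1.2 settles that case.

**Corollary 1.3.** *There is a constant $c$ such that every graph with no odd wheel as a t-minor is $c$-colourable.*

They also show that complements of h-perfect graphs satisfy $\chi\le\binom{\omega+1}{2}$, and conjecture a linear bound. A separate short argument gives the exact answer.

**Theorem 1.4.** *If the complement of $G$ is h-perfect, then $\chi(G)\le\lfloor 3\omega(G)/2\rfloor$.*

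Complete joins of 5-cycles and at most one further vertex attain this bound for every value of $\omega$ [4, Section 6].

Our results enlarge the class of graphs for which a bound holds. They do not improve the constant for t-perfect graphs, and they do not decide whether those graphs are 4-colourable.

### 1.1 Prior work

The bound of [4] for t-perfect graphs is 199053, and Novaković and Weltge [13] reduced it to 130. Both proofs first use the polytope to remove all short odd cycles with a few stable sets. Both then find an odd wheel t-minor. Neither step is available for LS₊-perfect graphs: the first rests on the exact list of inequalities, and odd wheels are themselves LS₊-perfect.

A combinatorial characterisation of LS₊-perfect graphs has been sought since the operator was introduced. Bianchi, Escalante, Nasini and Tunçel [2] conjecture that every facet of such a graph has near-bipartite support. The two smallest graphs that are not LS₊-perfect [7, 11] are partial wheels, and it is shown in [2] that no partial wheel is LS₊-perfect. The behaviour of the operator under the reverse of t-contraction is studied in [1, 2, 11]. We give direct proofs of the facts of this kind that we need.

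**Connection with χ-boundedness.** A hereditary class is *χ-bounded* if $\chi$ is bounded on it by a function of $\omega$. Scott and Seymour [14] proved this for graphs with no odd hole, also with a doubly exponential function. These graphs are tame, since $\Pi$ and the partial wheels have odd holes and a t-contraction cannot create one. Theorem 1.2 is therefore a common generalisation of the χ-boundedness results of [4] and [14].

Triangles are a real difficulty here. There are $K_4$-free graphs of arbitrarily large chromatic number whose triangle-free induced subgraphs are all 4-colourable [3].

### 1.2 Our approach

We use induction on the clique number. First, t-contractions and the induction hypothesis bound the chromatic number of every ball of radius six. This replaces the assumption of large odd girth.

Next, in a distance level of large chromatic number, we find an *arithmetic rope*. This structure, introduced in [4], is an induced cycle with many segments whose parities can be switched independently. Our construction follows [4]. To cope with triangles it uses the gradings and square edges of Chudnovsky, Scott, Seymour and Spirkl [5], and the common-neighbour argument of [14]. As in [13], a single grading replaces a case distinction.

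Finally we join three vertices of the rope through the earlier levels. The three joining paths may meet in a triangle, and their first vertices may have further neighbours anywhere on the rope. The main new observation is that, in a tame graph, each such vertex sees at most two short stretches of the rope. A long rope therefore has enough untouched segments to adjust all the relevant parities, and every possible shape of the junction yields a forbidden t-minor.

### 1.3 Organisation

Section 2 collects facts about t-minors. Section 3 reduces Theorem 1.1 to an induction step for tame graphs and bounds the chromatic number of balls. Section 4 constructs ropes, and Section 5 completes the induction step. Section 6 contains the proof of Theorem 1.4 and some open problems.

## 2 Preliminaries

Graphs are finite and simple. For $X\subseteq V(G)$ we abbreviate $\chi(G[X])$ to $\chi(X)$. The sets of vertices at distance exactly $j$ and at most $j$ from $v$ are $N^j(v)$ and $N^j[v]$. Distances are measured in $G$ unless we say otherwise.

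A set *covers* a disjoint set $X$ if each vertex of $X$ has a neighbour in it. Two sets are *anticomplete* if no edge joins them. A path is odd or even according to its number of edges.

If $L_0,L_1,\dots$ are the distance levels from a vertex of a connected graph $G$, then some level has $\chi(L_i)\ge\chi(G)/2$. Indeed, distinct levels of the same parity are anticomplete.

A t-contraction at an interior vertex of an induced path, when that vertex has degree two, shortens the path by two.

**Lemma 2.1.** *Every partial wheel has an odd wheel as a t-minor. It also has as a t-minor a partial wheel whose hub has exactly one non-neighbour, or exactly two non-neighbours that are adjacent.*

*Proof.* A t-contraction at a non-neighbour of the hub shortens one sector by two, and the sector disappears if its length was two. The number of odd sectors is unchanged. Repeating this ends in an odd wheel. In the graph just before the last step, one sector has length two or three and all the others have length one. ∎

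A t-contraction turns $\Pi$ into $K_4$, which is an odd wheel. So a graph with no odd wheel t-minor is tame and has clique number at most three. Thus Theorem 1.2 implies Corollary 1.3.

A *pyramid* consists of a triangle, a further vertex, and three paths from that vertex to the three vertices of the triangle, at least two of which have length at least two. A *prism* consists of two disjoint triangles and three paths matching their vertices. In both cases the paths are otherwise disjoint and there are no other edges.

**Lemma 2.2.** *A tame graph has none of the following as an induced subgraph:*

*(a) a pyramid whose three paths have the same parity;*

*(b) a prism with exactly one odd path;*

*(c) a subdivision of $K_4$, viewed as a cycle (the rim) joined to a centre by three paths (the spokes), in which each of the three rim paths has length at least five and forms an odd cycle with the spokes at its ends.*

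*Proof.* (a) If the paths are even, shorten them to length two to obtain $\Pi$. If they are odd, shorten them to lengths $1,1,3$. This gives a 5-cycle and a vertex with exactly three consecutive neighbours on it, which is a partial wheel.

(b) Contract one even path to a single vertex $h$. The other two paths and two triangle edges form an induced odd cycle. On it, $h$ has two sectors of length one, and $h$ is not adjacent to the interior of the remaining even path. This is a partial wheel.

(c) For each even spoke, perform a t-contraction at its end on the rim. This shortens the three incident paths by one each and keeps the three cycles odd. Now all spokes are odd, so all rim paths are odd, and they still have length at least three. Shortening the spokes to edges gives a partial wheel. ∎

Suppose a vertex $w$ outside an induced path $P$ has first and last neighbours $x,x'$ on $P$. If $x$ and $x'$ are distinct and non-adjacent, we can *divert* $P$ through $w$ by replacing the subpath between them with $xwx'$. The result is again induced.

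A *tripod* consists of three paths of positive length that start at a common vertex. A *net* consists of three paths of positive length that start at the three vertices of a triangle. The paths, called *legs*, are otherwise disjoint, and there are no other edges. The following fact is standard.

**Lemma 2.3.** *If $p_1,p_2,p_3$ are vertices of degree one in a connected graph, then some induced tripod or net has legs ending at $p_1,p_2,p_3$.*

*Proof.* Take an induced path $P$ from $p_1$ to $p_2$, and a shortest path from $p_3$ to a vertex $w$ with a neighbour on $P$. The neighbours of $w$ on $P$ are interior vertices of $P$. If there is just one, we have a tripod. If the first and last are adjacent, we have a net. Otherwise, diverting $P$ through $w$ gives a tripod. In the last two cases $w\ne p_3$, since $p_3$ has degree one. ∎

## 3 Reducing to tame graphs with easily coloured balls

Theorem 1.2 follows by induction on $\omega$, starting with $\tau=2$, from the next statement.

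**Theorem 3.1.** *Let $k,\tau\ge2$ be integers such that every tame graph with clique number less than $k$ is $\tau$-colourable. Then every tame graph with clique number at most $k$ is $\tau^{2000}$-colourable.*

We first derive Theorem 1.1 by showing that LS₊-perfect graphs are tame.

**Lemma 3.2.** *Every t-minor of an LS₊-perfect graph is LS₊-perfect.*

*Proof.* Let $G'$ arise from an LS₊-perfect graph $G$ by one operation. We define an injective linear map $\Lambda$ from $\mathbb R^{\{0\}\cup V(G')}$ to $\mathbb R^{\{0\}\cup V(G)}$. If $w$ was deleted, $\Lambda$ gives $w$ the value $0$. If a t-contraction at $w$ created the vertex $z$, then $\Lambda$ gives each neighbour of $w$ the value $x_z$ and gives $w$ the value $x_0-x_z$. Other coordinates are unchanged.

The map $\Lambda$ sends $K(G')$ into $K(G)$, and each $\Lambda^{T}e_v$ has the form $0$, $e_u$ or $e_0-e_u$. Hence, if $Y$ certifies $x\in\operatorname{LS}_+(G')$, then $\Lambda Y\Lambda^T$ certifies that the image of $x$ lies in $\operatorname{LS}_+(G)=\operatorname{SSP}(G)$.

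This image lies on the face given by $x_w=0$ in the first case, and by $x_w+x_u=1$ for all $u\in N(w)$ in the second. Every stable set on that face is the image of a stable set of $G'$. So $x\in\operatorname{SSP}(G')$. ∎

**Lemma 3.3.** *Let $G$ have $n$ vertices, none of them isolated, and let $a^Tx\le\beta$ be valid for $\operatorname{SSP}(G)$. Call a stable set tight if it gives equality, and suppose that some $n$ tight sets have linearly independent incidence vectors. Let $u$ be a vertex with $0<a_u<\beta$ that is not in every edge. Suppose that for every edge $e$ not containing $u$ and every vertex $v\ne u$,*

- *some tight set contains $u$ and is disjoint from $e$, and*
- *some tight set is disjoint from $e\cup\{v\}$.*

*Then $G$ is not LS₊-perfect.*

*Proof.* Write $Y^S=(1,\mathbf 1_S)(1,\mathbf 1_S)^T$. Put $\theta=1-a_u/\beta$, choose $\lambda$ with $\theta^2<\lambda<\theta$, and for small $\varepsilon\in(0,1)$ let

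$$Y=\sum_{S\text{ tight}}Y^S+\varepsilon\left(\lambda Y^{\varnothing}-Y^{\{u\}}\right).$$

Then $Ye_0=\operatorname{diag}Y$. The first sum is positive semidefinite, and its kernel is spanned by $g=(\beta,-a)$. Since

$$g^T\left(\lambda Y^\varnothing-Y^{\{u\}}\right)g=\beta^2(\lambda-\theta^2)>0,$$

the matrix $Y$ is positive definite when $\varepsilon$ is small enough.

As no vertex is isolated, $K(G)$ is defined by the non-negativity of the forms $x_i$ for $i\in V(G)$ and $x_0-x_i-x_j$ for $ij\in E(G)$. Each form takes the value $0$ or $1$ on each stable set. Its value on $Ye_v$ is the total weight of the stable sets that contain $v$ and on which it equals $1$. The same holds for $Y(e_0-e_v)$ with the sets that avoid $v$.

Only $\{u\}$ has negative weight, namely $-\varepsilon$. It therefore suffices to show that whenever $\{u\}$ is counted, a tight set is counted too. The set $\{u\}$ is counted only in the columns $Ye_u$ and $Y(e_0-e_v)$ with $v\ne u$, and only for the form $x_u$ and the forms of edges not containing $u$.

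For the edge forms, the two hypotheses give the required tight sets. For the form $x_u$ we need, for each $v\ne u$, a tight set that contains $u$ and avoids $v$. The first hypothesis provides one, because $v$ is either adjacent to $u$ or lies in an edge not containing $u$.

Hence $Y/Y_{00}$ certifies a point of $\operatorname{LS}_+(G)$. That point violates $a^Tx\le\beta$, since $g^TYe_0=\varepsilon\beta(\lambda-\theta)<0$. ∎

*Proof of Theorem 1.1, assuming Theorem 1.2.* By Lemmas 2.1 and 3.2, it suffices to apply Lemma 3.3 to $\Pi$ and to the reduced partial wheels of Lemma 2.1.

Consider such a wheel, with hub $h$ and cycle $C$ of length $2m+1\ge5$. Let $u$ be a non-neighbour of $h$. The inequality

$$(m-1)x_h+\sum_{v\in V(C)}x_v\le m$$

is valid. The $2m+1$ maximum stable sets of $C$ and the set $\{h,u\}$ are tight and linearly independent.

Let $e$ be an edge of $C$ not containing $u$. Then $\{h,u\}$ contains $u$ and avoids $e$. It also avoids $v$ unless $v=h$, and in that case we use the maximum stable set of $C$ that avoids $e$. Now let $e=hw$. The path $C-w$ is the disjoint union of two tight sets, both avoiding $e$. One of them contains $u$, and one of them avoids $v$. So Lemma 3.3 applies.

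Label $\Pi$ so that $t_1t_2t_3$ is its triangle, $s_i$ is adjacent to $t_i$, and $u$ is adjacent to $S=\{s_1,s_2,s_3\}$. The inequality

$$2x_u+\sum_i(x_{s_i}+x_{t_i})\le3$$

is valid. The seven sets $S$, $\{u,t_i\}$ and $(S\setminus\{s_i\})\cup\{t_i\}$ are tight and linearly independent. For $e=t_1t_2$, the disjoint sets $\{u,t_3\}$ and $S$ verify both hypotheses. For $e=s_1t_1$, the sets $\{u,t_2\}$ and $\{u,t_3\}$ do so. The other edges are symmetric. ∎

**From now until the end of Section 5, $k$ and $\tau$ are as in Theorem 3.1, and $G$ is a tame graph with $\omega(G)\le k$.** We put $\kappa=2\tau^6$.

**Lemma 3.4.** *For every vertex $v$ and every $j\geq 1$ we have $\chi(N^j(v))\le\tau^j$. Consequently $\chi(N^6[v])\le\kappa$.*

*Proof.* The case $j=1$ holds because $N(v)$ has clique number less than $k$. We prove the following claim.

> Let $S_0=\{v\},S_1,\dots,S_j$ be stable sets, with $j\ge1$ and $S_i\subseteq N^i(v)$, each covering the next. If $S_j$ covers $X\subseteq N^{j+1}(v)$, then $\chi(X)\le\tau$.

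By induction on $j$, the claim shows that $N^j(v)$ is a union of $\tau^j$ stable sets, each of which ends such a sequence. This proves the first assertion. The second follows because distinct levels of the same parity are anticomplete.

To prove the claim, delete all vertices outside $S_0\cup\dots\cup S_j\cup X$. Perform a t-contraction at $v$, then at the resulting vertex, and so on, $j-1$ times in all. We obtain a tame graph consisting of $G[S_j\cup X]$ and a vertex $v'$ whose neighbourhood is $S_j$.

Suppose that a clique $K\subseteq X$ with $|K|\ge3$ has no common neighbour in $S_j$. Take a minimal $I\subseteq S_j$ covering $K$. Then $|I|\ge2$, and each member of $I$ has a neighbour in $K$ that no other member has.

If $|I|\ge3$, then three members of $I$, these private neighbours and $v'$ induce $\Pi$. If $I=\{s,s'\}$, with private neighbours $y,y'$, then $v'syy's'$ is an induced 5-cycle. A third vertex of $K$ is adjacent to $y$, to $y'$ and to at least one of $s,s'$, but not to $v'$. It is thus the hub of a partial wheel. Both outcomes are impossible.

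It follows that $\omega(G[X])\le\max(2,k-1)$, which proves the claim when $k\ge3$.

Let $k=2$, and suppose that $X$ contains an induced odd cycle $C$, necessarily of length at least five. For any $I\subseteq S_j$, we can delete $S_j\setminus I$ and t-contract at $v'$. This produces a vertex whose neighbours on $C$ are exactly the vertices covered by $I$. By tameness, if $I$ covers both ends of two edges of $C$, then $I$ covers all of $C$.

Choose $I$ with $|I|\le3$ covering three consecutive vertices of $C$. Then $I$ covers $C$. Since $G$ is triangle-free, each member of $I$ has a stable neighbourhood, so no two members cover $C$. Hence each of the at most three pairs in $I$ covers both ends of at most one edge. But every edge of $C$ has both ends covered by some pair, a contradiction. So $G[X]$ is bipartite. ∎

## 4 Arithmetic ropes in the presence of triangles

An *$r$-rope* in $G$ consists of vertices $q_i$ and paths $Q_i^0,Q_i^1$ from $q_i$ to $q_{i+1}$, for $i\in\mathbb Z_r$, with the following properties:

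- the vertices $q_i$ are pairwise at distance at least seven;
- $Q_i^0$ and $Q_i^1$ have different parities;
- every choice of one of $Q_i^0,Q_i^1$ for each $i$ gives an induced cycle.

Apart from the distance, this is the arithmetic rope of [4]. We call $V(Q_i^0)\cup V(Q_i^1)$ *segment $i$*. Fix

$$r=400,\qquad c_0=(r+1)\kappa+1.$$

**Theorem 4.1.** *If $X\subseteq V(G)$ and $\chi(X)\ge2(9\tau)^rc_0$, then $G$ has an $r$-rope with all its vertices in $X$.*

The next lemma builds one segment.

**Lemma 4.2.** *Let $B,C\subseteq V(G)$ be disjoint, and let $q\notin B\cup C$ be such that $G[C\cup\{q\}]$ is connected. Suppose that $\chi(C)\ge9\tau c$, where $c\ge c_0$, and let $Z$ be a set of at most $r$ vertices. Then there are $q'\in C$, $C'\subseteq C$ and two induced paths from $q$ to $q'$ of different parities, such that the union $Q$ of their vertex sets satisfies the following:*

1. *$G[C'\cup\{q'\}]$ is connected and $\chi(C')\ge c$;*
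2. *$C'$ is disjoint from $Q$ and anticomplete to $Q\setminus\{q'\}$;*
3. *each vertex of $Q\setminus(C\cup\{q\})$ lies in $B\cap N^2[q']$ and has a neighbour in $C$;*
4. *no vertex of $B$ with a neighbour in $C'$ has a neighbour in $Q\setminus N^3[q']$;*
5. *$q'$ is at distance at least seven from every vertex of $Z$.*

*Proof.* Let $M_0,M_1,\dots$ be the distance levels from $q$ in $G[C\cup\{q\}]$, and choose $t$ with $\chi(M_{t+1})\ge\chi(C)/2$. By Lemma 3.4, $t\ge1$. Let $M=M_0\cup\dots\cup M_{t-1}$, and order $M$ linearly so that levels do not decrease.

Let $A$ be the set of vertices of $B\cup M_t$ that have a neighbour in $M$. For $a\in A$, let $m(a)$ be its first neighbour in $M$. Order $A$ linearly so that $m(a)$ does not decrease.

The *anchor* $a(y)$ of a vertex $y\in M_{t+1}$ is its first neighbour in $A$. We say that $y$ is *earlier* than $y'$ if $a(y)$ strictly precedes $a(y')$. In that case $a(y)$ is not adjacent to $y'$.

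Let $P_y$ be a shortest path in $G[M]$ from $q$ to $m(a(y))$, followed by $a(y)$ and $y$. This path is induced, by the definition of $m$ and because $M$ is anticomplete to $M_{t+1}$.

Remove from $M_{t+1}$ all vertices within distance six of $Z$. This lowers the chromatic number by at most $r\kappa\le\tau c/2$. Split the remaining vertices according to the parity of $P_y$. One of the two parts, say $Y$, has $\chi(Y)\ge2\tau c$.

**Square edges.** An edge $uv$ of $G[Y]$ is *square* if $a(u)$ is not adjacent to $v$ and $a(v)$ is not adjacent to $u$. Let $H$ be the graph on $Y$ formed by the square edges. Vertices with the same anchor are non-adjacent in $H$.

If a clique of $G[Y]$ contains no square edge, then the last anchor of its vertices is adjacent to the whole clique. So every stable set of $H$ has clique number less than $k$ in $G$, and is $\tau$-colourable in $G$. Therefore $\chi(H)\ge2c$.

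**Active vertices.** Call $w\in Y$ *active* if there is a path $R$ in $H$, with all its vertices earlier than $w$, such that one end $y$ of $R$ is adjacent to $w$ in $G$, the other end lies in $N^3(y)$, and $V(R)\subseteq N^3[y]$.

We claim that the inactive vertices induce a $(\kappa+1)$-colourable subgraph of $H$. Let $D$ be a component of this subgraph, and let $W$ be the set of its vertices with the last anchor. Then $W$ is stable in $H$.

Each component $D'$ of $D-W$ has a vertex $y$ with a neighbour $w\in W$. We have $V(D')\subseteq N^2[y]$, since otherwise a shortest path in $D'$ from $y$ to a vertex outside $N^2[y]$ would make $w$ active. So $D'$ is $\kappa$-colourable, and the claim follows.

Consequently, some component $X$ of the subgraph of $G$ induced by the active vertices has $\chi(X)\ge2c-\kappa-1$. Choose a vertex of $X$ with the first anchor, and let $R$ and $y$ witness that it is active. All vertices of $R$ are earlier than all vertices of $X$.

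The set $X_0$ of vertices of $X$ with a neighbour on $R$ is non-empty and is contained in $N^4[y]$. Hence $X-X_0$ has a component $X'$ with $\chi(X')\ge2c-2\kappa-1\ge c$. As $X$ is connected, some $z\in X_0$ has a neighbour in $X'$. The ends of $R$ are at distance three, so $z$ is not adjacent to both. Thus $R$ has an edge $uv$ such that $z$ is adjacent to $v$ and not to $u$.

**The two paths.** Put $q'=v$ and $C'=V(X')\cup\{z\}$. Take the path $P_v$, and the path $P_u$ followed by $v$. The latter is induced because $uv$ is square. The two paths have different parities because $u,v\in Y$.

Properties 1, 3 and 5 are immediate. For property 2, the set $C'$ is anticomplete to $M$ and to $u$. It is also anticomplete to $a(u)$ and $a(v)$, because $u$ and $v$ are earlier than all its vertices.

For property 4, let $b\in B$ have a neighbour in $C'$. Either $b$ has no neighbour in $M$, or $b$ belongs to $A$ and comes after both $a(u)$ and $a(v)$. In either case, $b$ has no neighbour in $M$ that precedes $m(a(u))$ or $m(a(v))$. Its neighbours in $Q$ are therefore among

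$$u,\ v,\ a(u),\ a(v),\ m(a(u)),\ m(a(v)),$$

all of which lie in $N^3[v]$. ∎

*Proof of Theorem 4.1.* We may assume that $G[X]$ is connected. Let $L_0,L_1,\dots$ be the distance levels from a vertex in $G[X]$. Choose $s$ and the vertex set $C_1$ of a component of $G[L_{s+1}]$ with $\chi(C_1)\ge(9\tau)^rc_0$. By Lemma 3.4, $s\ge2$. Let $q_1\in L_s$ have a neighbour in $C_1$, and put $B=L_s\setminus\{q_1\}$.

For $i=1,\dots,r$, apply Lemma 4.2 to $B$, $C_i$ and $q_i$, with $c=(9\tau)^{r-i}c_0$ and $Z=\{q_1,\dots,q_i\}$. We obtain $q_{i+1}$, a set $C_{i+1}\subseteq C_i$, and two paths from $q_i$ to $q_{i+1}$ with combined vertex set $Q_i$. The vertices $q_1,\dots,q_{r+1}$ are pairwise at distance at least seven.

Every choice of one path for each $i$ gives an induced path from $q_1$ to $q_{r+1}$. To see this, let $i<j$ and $y\in Q_j\setminus\{q_j\}$. If $y\in C_j$, then property 2 shows that $y\notin Q_i$ and that $y$ has no neighbour in $Q_i\setminus\{q_j\}$.

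Otherwise, $y$ lies in $B\cap N^2[q_{j+1}]$ and has a neighbour in $C_j\subseteq C_{i+1}$. By property 4, any neighbour of $y$ in $Q_i$ lies in $N^3[q_{i+1}]$. Such a neighbour would put $q_{i+1}$ and $q_{j+1}$ within distance six, so there is none. For the same reason $y\notin Q_i$.

It remains to close the rope. Since $\chi(C_{r+1})>(r+1)\kappa$, some $x\in C_{r+1}$ is at distance at least seven from all of $q_1,\dots,q_{r+1}$. Let $b\in L_s$ be a neighbour of $x$. Then $b\in B$, and by properties 3 and 4 it neither lies in nor has a neighbour in any $Q_i$.

Take an induced path $P_1$ from $q_{r+1}$ to $b$ with interior in $C_{r+1}$. By property 2, adding $P_1$ keeps all our paths induced.

Let $a_1,a_2\in L_{s-1}$ be neighbours of $q_1$ and $b$ respectively. Take an induced path $P_2$ from $b$ to $q_1$ with interior in $\{a_1,a_2\}\cup L_0\cup\dots\cup L_{s-2}$. The vertices used before $P_2$ lie in $L_s\cup L_{s+1}$. Those in $L_s$, other than $q_1$ and $b$, are within distance two of some $q_j$ with $j\ge2$. They are not adjacent to $a_1$, as $a_1$ is adjacent to $q_1$. They are not adjacent to $a_2$, as $a_2\in N^2[x]$.

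So extending both paths of the last segment along $P_1$ and $P_2$ gives an $r$-rope. ∎

## 5 Partial wheel t-minors

*Proof of Theorem 3.1.* Since $\tau\ge2$, we have $9\le\tau^{3.2}$ and $4c_0\le\tau^{18}$. Hence $4(9\tau)^rc_0\le\tau^{2000}$. Suppose for a contradiction that $\chi(G)\ge4(9\tau)^rc_0$. We may assume that $G$ is connected.

Let $L_0,L_1,\dots$ be the distance levels from a vertex, and choose $t$ with $\chi(L_t)\ge\chi(G)/2$. By Lemma 3.4, $t\ge7$. By Theorem 4.1, $L_t$ contains an $r$-rope, for which we use the notation of Section 4.

For each $i$, choose a neighbour $p_i\in L_{t-1}$ of $q_i$ and a neighbour $y_i\in L_{t-2}$ of $p_i$. For distinct $a,b,c$, the graph induced by

$$\{p_a,p_b,p_c,y_a,y_b,y_c\}\cup L_0\cup\dots\cup L_{t-3}$$

is connected. In it $p_a,p_b,p_c$ have degree one, because the $q_i$ are far apart. Lemma 2.3 gives an induced tripod or net in this graph with legs ending at $p_a,p_b,p_c$. Fix one and call it the *connector* of $\{a,b,c\}$. Its only vertices with neighbours on the rope are $p_a,p_b,p_c$.

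A vertex *touches* a segment if it has a neighbour in it. Two segments are *separated* if they are neither equal nor consecutive in $\mathbb Z_r$.

**Claim 1.** *Suppose that $a=b$, or that $p_a$ and $p_b$ are joined by an even induced path with interior in $L_0\cup\dots\cup L_{t-2}$. Then there are no three pairwise separated segments each touched by $p_a$ or $p_b$.*

Suppose that there are three such segments. In each, choose a path containing a neighbour of $p_a$ or $p_b$, and mark that neighbour. Choose the other paths of the rope arbitrarily. Each of the three arcs between the marked vertices contains the whole chosen path of some further segment. By switching these paths we can make all three arcs odd.

Delete everything except this cycle and the even path from $p_a$ to $p_b$, and t-contract that path to a single vertex. This vertex has at least three odd sectors on an induced odd cycle. It is adjacent to at most two of the $q_i$, so it is the hub of a partial wheel. This proves Claim 1.

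The vertex $p_i$ touches segments $i-1$ and $i$. Call $i$ *local* if $p_i$ touches only segments in $\{i-2,i-1,i,i+1\}$. If $i$ is not local, fix a segment $f_i$ outside this set that is touched by $p_i$. Then $f_i$ is separated from $i$. By Claim 1 with $a=b=i$, every segment touched by $p_i$ belongs to

$$\{i-2,i-1,i,i+1\}\cup\{f_i-1,f_i,f_i+1\}.\tag{1}$$

**Claim 2.** *Let $a,b,c$ be distinct, and let $P$ be a subpath of one of the induced cycles given by the rope. Suppose that:*

- *the only neighbour of $p_a$ on $P$ is its first vertex, and the only neighbour of $p_c$ on $P$ is its last vertex;*
- *$p_b$ has neighbours on $P$, the first being $x$ and the last $x'$;*
- *the parts of $P$ before $x$ and after $x'$ each contain the whole chosen path of a segment touched by none of $p_a,p_b,p_c$.*

*Then the connector of $\{a,b,c\}$ is a tripod, and $x$ and $x'$ are not adjacent.*

If $x$ and $x'$ are distinct and non-adjacent, divert $P$ through $p_b$. The path and the connector now form an induced subgraph consisting of three paths between two junctions. One junction is the centre or the triangle of the connector. The other is the vertex $x$ if $x=x'$, the triangle $xx'p_b$ if $x$ and $x'$ are adjacent, and the vertex $p_b$ if we diverted.

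Switching the paths in the two untouched segments keeps this subgraph induced. It lets us choose freely the parities of the path through $p_a$ and the path through $p_c$. If exactly one junction is a triangle, we can therefore obtain a pyramid whose paths have equal parity. If both are triangles, we can obtain a prism with exactly one odd path. Lemma 2.2 excludes both, which proves Claim 2.

Let $I$ be the set of the 40 multiples of 10 in $\mathbb Z_r$.

**Case 1: three indices $a,b,c\in I$ are local.**

Take any induced cycle given by the rope. The neighbours of $p_a$, $p_b$ and $p_c$ on it lie in three disjoint stretches, with untouched segments between any two of them. Apply Claim 2 three times, with each of $a,b,c$ in the middle. The connector is a tripod, and for each of the three vertices, its first and last neighbours in its stretch are equal or non-adjacent.

Divert the cycle through those of $p_a,p_b,p_c$ that have more than one neighbour on it. Together with the tripod, we obtain an induced subdivision of $K_4$ with this cycle as its rim. Each rim path contains the chosen path of an untouched segment. Hence it has length at least seven, and its parity can be switched independently of the others. This contradicts Lemma 2.2(c).

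**Case 2: at least 38 indices in $I$ are not local.**

We first find distinct non-local indices $a,b,c\in I$ and an interval $J\subsetneq\mathbb Z_r$ containing them such that:

(i) any two segments in $J$ touched by different vertices among $p_a,p_b,p_c$ are separated;

(ii) $f_i$ is separated from $j$ for all distinct $i,j\in\{a,b,c\}$.

Say that non-local indices $i,j\in I$ *clash* if an element of $\{i,f_i\}$ is within cyclic distance five of an element of $\{j,f_j\}$. If some three indices are pairwise non-clashing, take them as $a,b,c$. Let $J$ consist of all segments except one that none of $p_a,p_b,p_c$ touches. Then (ii) is clear, and (i) follows from (1).

Otherwise, a maximal set of pairwise non-clashing indices has at most two members. So there is a set of at most four points of $\mathbb Z_r$ such that, for each of our 38 indices $i$, either $i$ or $f_i$ is within distance five of one of these points.

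At most eight members of $I$ are within distance five of these points. Hence at least 30 indices $i$ have $f_i$ within distance five of one of them, and at least eight have $f_i$ within distance five of the same point $z$. At most three members of $I$ are within distance ten of $z$. We can thus choose $a,b,c$ among these eight, all at distance at least eleven from $z$.

Let $J$ consist of the segments at distance at least seven from $z$. Then (ii) holds. By (1), each of the three vertices $p_i$ touches within $J$ only segments in $\{i-2,\dots,i+1\}$, so (i) holds too.

Now take a shortest subinterval $J'$ of $J$ in which each of $p_a,p_b,p_c$ touches a segment. By (i) and minimality, we may relabel so that, within $J'$, the vertex $p_a$ touches only the first segment and $p_c$ touches only the last. The second and the penultimate segments are then touched by none of the three, and the segments touched by $p_b$ lie between these two.

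Choose the paths of the rope so that each of $p_a,p_b,p_c$ has a neighbour on a chosen path in $J'$. Let $P$ run through $J'$ from the last neighbour of $p_a$ to the first neighbour of $p_c$. Claim 2 applies to $P$, so the connector of $\{a,b,c\}$ is a tripod.

Two of its legs have the same parity. They form an even induced path between $p_i$ and $p_j$ for some distinct $i,j\in\{a,b,c\}$. These two vertices touch the segments $i$, $f_i$ and $j$, which are pairwise separated by (ii) and the choice of $f_i$ and $I$. This contradicts Claim 1 and completes the proof. ∎

## 6 Concluding remarks and open problems

We now prove the bound for complements of h-perfect graphs. We use a theorem of Gallai [8]: if $\chi(F)=k$, deleting any vertex of $F$ lowers its chromatic number, and the complement of $F$ is connected, then $F$ has at least $2k-1$ vertices. Gyárfás, Li, Machado, Sebő, Thomassé and Trotignon [10] used this theorem in a similar way for complements of 3-colourable graphs.

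*Proof of Theorem 1.4.* Let $\theta(H)$ be the least number of cliques covering $V(H)$. We must show that $\theta(H)\le3\alpha(H)/2$ for every h-perfect graph $H$.

Induced subgraphs of h-perfect graphs are h-perfect. Let $H$ be a counterexample with the fewest vertices, say $n$, and write $\alpha=\alpha(H)$. Then $\alpha\ge2$, the graph $H$ is connected, and $\theta(H-v)<\theta(H)$ for every vertex $v$. Gallai's theorem, applied to the complement of $H$, gives $\theta(H)\le(n+1)/2$.

No clique $K$ meets every maximum stable set of $H$. Otherwise, minimality would give

$$\theta(H)\le1+\theta(H-K)\le1+\tfrac32(\alpha-1)<\tfrac32\alpha.$$

By h-perfection and linear programming duality, $\alpha$ is the least cost of a fractional cover of $V(H)$ by cliques and odd cycles of length at least five. Here a clique costs $1$ and a cycle $C$ costs $(|V(C)|-1)/2$. By complementary slackness, a clique with positive weight in an optimal cover meets every maximum stable set. So an optimal cover uses only cycles.

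Each such cycle costs at least $2|V(C)|/5$, and hence $\alpha\ge2n/5$. Therefore

$$\theta(H)\le\frac{n+1}{2}\le\frac{5\alpha}{4}+\frac12\le\frac{3\alpha}{2},$$

a contradiction. ∎

We made no attempt to optimise the number 2000 in Theorem 1.2. A polynomial bound there would give one for graphs with no odd hole. LS₊-perfect graphs have further forbidden subgraphs, such as certain one-vertex extensions of odd antiholes [2], and we have not used these. We know of no lower bound better than the one given by joins of 5-cycles.

**Problem 6.1.** *Are LS₊-perfect graphs linearly χ-bounded?*

The linear and semidefinite operators of [12] can both be iterated. For one round, χ-boundedness now holds for both of them.

**Problem 6.2.** *For each fixed $\ell$, is the class of graphs whose stable set polytope is obtained after $\ell$ rounds of either operator χ-bounded?*

Our proof does not extend directly to $\ell\geq 2$. Partial wheels are then no longer excluded, and both Lemma 3.4 and Claim 1 depend on their absence.
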